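\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\K{\mathbb{K}}
\newcommand\Gm{\mathbb{G}_{\mathrm m}}
\newcommand\cR{\mathcal{R}}
\newcommand\cM{\mathcal{M}}
\newcommand\cD{\mathcal{D}}
\newcommand\bn{\mathbf{n}}
\newcommand\ns[1]{{}^*\!#1}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
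\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\begin{document}
\title{Integer powers in the complex field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the first-order theory of the complex field with power maps $x\mapsto x^{n_1},\dots,x\mapsto x^{n_k}$ depends on the exponents. The sets of exponents defined by sentences with complex parameters are exactly the Boolean combinations of conditions $\gcd(P_1(\bn),\dots,P_r(\bn))\mid Q(\bn)$. Quantifiers can be reduced uniformly in the exponents, and all limit theories are stable. We also prove a theorem on likely intersections with arbitrary subtori. The results are unconditional.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The simplest multiplicative endomorphisms of a field are the power maps. In \cite{dE22}, d'Elb\'ee constructed the model companion ACFH of fields with a multiplicative endomorphism. He showed that ultraproducts of power maps are never models of it, and left open the description of their theory. We give this description over the complex field, for any number of power maps at once.

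For $\bn=(n_1,\dots,n_k)\in\Z^k$, let $\C_\bn$ be the field $\C$ with the function symbols $\theta_1,\dots,\theta_k$ interpreted by $\theta_i(x)=x^{n_i}$ and $\theta_i(0)=0$. A \emph{gcd condition} is a set of the form
\[
\{\bn\in\Z^k : \gcd(P_1(\bn),\dots,P_r(\bn))\text{ divides }Q(\bn)\},
\]
where the $P_j$ and $Q$ are integer polynomials. Polynomial equations and congruences are examples.

\begin{alphatheorem}\label{A}
A subset of $\Z^k$ has the form $\{\bn:\C_\bn\models\varphi\}$, for a sentence $\varphi$ with parameters in $\C$, if and only if it is a Boolean combination of gcd conditions.
\end{alphatheorem}

A gcd condition says that $x^{P_1(\bn)}=\dots=x^{P_r(\bn)}=1$ implies $x^{Q(\bn)}=1$. So every first-order question about polynomial equations in integer powers reduces to a question about roots of unity.

\subsection*{Exponential equations with quantifiers}
A quantifier-free sentence is a combination of exponential equations such as $\sum_j c_j a_{j1}^{n_1}\cdots a_{jk}^{n_k}=0$. These are governed by the Skolem--Mahler--Lech theorem and by Laurent's theorem \cite{Lau84}. Theorem~\ref{A} allows arbitrary quantifiers over $\C$. For one exponent, the truth value of every sentence is eventually periodic (Corollary~\ref{periodic}).

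For any $k$, the truth of a fixed sentence in $\C_\bn$ can be tested in time polynomial in the number of \emph{digits} of $\bn$. Results of this kind were known for common zeros of sparse polynomials in one variable \cite{FGS08,ALS15}. In several variables, \cite{ALS15} has a partial result that assumes an effective form of Zilber's conjecture on intersections with tori.

\subsection*{Stability}
The group $\C^\times$ is a module over $\Z[\theta_1,\dots,\theta_k]$. A \emph{module formula} is a formula about this module.

\begin{alphatheorem}\label{B}
Every formula is equivalent, in all the $\C_\bn$ simultaneously, to a Boolean combination of formulas $\exists y\,(\alpha(x,y)\wedge\beta(x,y))$, where $\alpha$ is a quantifier-free formula of rings and $\beta$ is a module formula. Every ultraproduct of structures $\C_\bn$ is stable.
\end{alphatheorem}

By contrast, ACFH is not simple \cite{dE22}, and the Frobenius maps converge to the unstable theory ACFA \cite{Hru04}. Closer relatives are Koiran's limit theory of generic polynomials \cite{Koi05} and Zilber's fields with raising to powers \cite{Zil03,Zil15}. We use Zilber's predimension and his notion of rotundity. His powers are multivalued, and his description of the complex field applies to generic real exponents, through \cite{BKW10}.

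\subsection*{Likely intersections}
The geometric heart of the paper is the following statement.

\begin{alphatheorem}\label{C}
Let $G$ be a power of $\Gm$ over $\C$ and let $d\geq1$. There is a finite set $\mathcal F$ of nontrivial characters of $G$ with the following property. Let $V\subseteq G$ be an irreducible variety contained in no coset of a proper subtorus, and let $Z$ be a hypersurface not containing $V$, both of degree at most $d$. Let $T$ be a subtorus on which no member of $\mathcal F$ is trivial. If $V\to G/T$ is dominant, then $V\setminus Z\to G/T$ is surjective.
\end{alphatheorem}

Dill and Gallinaro \cite[Theorem 1.1]{DG25} proved surjectivity of $V\to G/T$ for a fixed geometrically non-degenerate $V$. We need degenerate varieties, such as products, and uniformity in the coefficients. Our method is different from theirs. We impose all the equations of $T$ but one, chosen by the geometry of numbers, and count the solutions of the last equation on the resulting curve.

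\subsection*{Unlikely intersections}
The other ingredient is a Schanuel property for nonstandard integer powers (Theorem~\ref{SP}). It is a reformulation of the non-density form of Zilber's conjecture on intersections with tori \cite{Zil02}; see \cite[Chapter 6]{Bay09} for this connection. We have no published proof to cite, so we give one.

Its plan is the same as that of OpenAI's proof for abelian varieties \cite{OAI26}: separate the scales of the heights, copy the slower coordinates, and apply Vojta's method with the product theorem over fields of bounded degree. Barroero, Dill and K\"uhne \cite{BDK26} use a related strategy for two curves. We do not use the results of either paper. At the bounded scale we construct the auxiliary function by counting polynomials, where they use equidistribution. The two height estimates are proved in Appendix~\ref{app}.

\section*{Preliminaries and notations}

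\textbf{Convention.} We work in a highly saturated nonstandard universe. \emph{Small} means of cardinality below its saturation. Put $\K=\ns\Qb$. Unless they are called internal, varieties, polynomials and characters over $\K$ or $\ns\C$ are meant in the ordinary sense, so they have standard degree. Varieties are irreducible. The constants implied by $O$, $\lesssim$ and $\asymp$ are standard, $o(H)$ is an infinitesimal multiple of $H$, and $H\ll H'$ means $H=o(H')$.

We write $h$ for the absolute affine Weil height of a tuple. Sums over places are normalised as in its definition. The elements of height $O(H)$ for $H\geq 1$, and those of height $o(H)$ for infinite $H$, form algebraically closed subfields $\K_{O(H)}$ and $\K_{o(H)}$ of $\K$. Let $k_0$ be the union of the internal number fields of standard degree. It is algebraically closed, and $k_0\cap\K_{O(1)}=\Qb$ by Northcott's theorem.

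Let $G$ be a torus with character lattice $X$. Sublattices $\Lambda\subseteq X$ are taken saturated. For $Y\subseteq G$, let $Y_\Lambda$ be the closure of its image in the torus with character lattice $\Lambda$. For a space or lattice $S$ of characters with coefficients in some ring, $S_\Lambda$ is its intersection with the span of $\Lambda$. A variety is \emph{free} if no nontrivial character is constant on it.

Let $Y$ be defined over an algebraically closed field $E$ of characteristic $0$, and let $S\subseteq X\otimes E$ be a subspace. Each $\lambda\in S$ gives a form $d\log\lambda=\sum\lambda_j\,dz_j/z_j$ on $Y$. We denote by $\rk_YS$ and $\ker_YS$ the rank and kernel of the map $S\otimes E(Y)\to\Omega_{E(Y)/E}$. We say that $S$ is \emph{full} on $Y$ if $\rk_YS=\dim Y$. The next lemma is Ax's argument, run on a product.

\begin{lemma}\label{ax}
Let $Y=\prod Y_i\subseteq\prod G_i$. There is a sublattice $\Lambda=\bigoplus\Lambda_i$ such that $\ker_YS$ lies in the span of $\Lambda$ and $S_\Lambda$ is full on $Y_\Lambda$.
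\end{lemma}
\begin{proof}
Let $F=E(Y)$. Let $\cD$ be the set of $E$-derivations of $F$ that annihilate the forms coming from $S$, and let $C$ be its field of constants. These forms are closed, so their Lie derivatives along $\cD$ vanish. Hence $\ker_YS$ is stable under $\cD$, and its reduced echelon basis has entries in $C$.

Let $(\lambda_i)$ belong to this basis. Since $\Omega_{F/E}$ is the direct sum of the pull-backs from the factors, each $d\log\lambda_i$ vanishes. It therefore vanishes in $\Omega_{F/C}$. By \cite[Lemma 4]{Ax71}, $\lambda_i$ lies in the span of the lattice $\Lambda_i$ of characters of $G_i$ that restrict to elements of $C$. If $S$ is not full then $\cD\neq0$, so $\Lambda\neq X$. We then repeat the argument with $Y_\Lambda$ and $S_\Lambda$, which have the same kernel.
\end{proof}

\begin{corollary}[Ax]\label{axcor}
Let $z$ be a point of $G$ over an extension of $E$. Let $\cD$ be a set of $E$-derivations annihilating $d\log\lambda(z)$ for all $\lambda\in S$, and let $\Lambda$ consist of the characters $\chi$ with $\cD\chi(z)=0$. Then
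\[\td(z/E)\geq\dim S-\dim S_\Lambda+\operatorname{rank}(Dz)_{D\in\cD}.\]
\end{corollary}
\begin{proof}
Apply Lemma~\ref{ax} to the locus of $z$. The lattice it gives is contained in $\Lambda$, by fullness. So the forms have rank at least $\dim S-\dim S_\Lambda$, and $\cD$ annihilates them.
\end{proof}

A subtorus $T$ is \emph{asymptotic} to $Y$ if $T^\perp=\{\chi:\nu(\chi)=0\}$ for a valuation $\nu$ on $E(Y)$, trivial on $E$, such that $\nu(X)$ has rank $\dim Y$. These are the tori spanned by the maximal cones of the tropicalisation of $Y$. They do not change under embeddings of the field of definition.

\begin{fact}\label{trop}\mbox{}
\begin{enumerate}
\item A variety has finitely many asymptotic tori. Those of a product are the products of those of the factors.
\item If $E=\C$ and $S$ is defined over $\R$, then $\rk_YS=\max_T\dim S|_T$, where $T$ is asymptotic to $Y$.
\item Let $T'$ be asymptotic to $Y'$. There is a point $\beta$, rational over any given algebraically closed field of definition of $Y'$, with the following property. Let $P\neq0$ be a Laurent polynomial vanishing on a product $Y_1\times Y'$, and group its terms according to the character they induce on $T'$. Then one of the nonzero groups vanishes on $Y_1\times\{\beta\}$.
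\end{enumerate}
\end{fact}

For (1), see \cite[Chapter 3]{MS15}. For (2), complete an independent subspace by coordinates to dimension $\dim Y$ and apply \cite[Section 3]{DG25}. For (3), an initial degeneration of $Y'$ contains a coset $\beta T'$, and one considers the initial form of $P$. Degenerations are Zariski closures, so (3) also holds for internal $P$.

When $S$ is real and $Y=\prod Y_i$ is defined over $\K$, we compute $\rk_YS$ after embedding a countable field of definition of each factor in $\C$. By (2), the embeddings do not matter. Nor do they matter for the statement that $\ker_YS$ lies in the span of $\Lambda$, which means $\rk_YS-\rk_YS_\Lambda=\dim S-\dim S_\Lambda$.

\section{The predimension}

\subsection{Heights at separated scales}

\begin{definition}
A \emph{configuration} consists of hyperintegers $1\leq H_1\ll\dots\ll H_s$, tori $G_i$ with character lattices $X_i$, and points $p_i\in G_i(\K_{O(H_i)})$. The \emph{symbol} of $\lambda=(\lambda_i)\in\bigoplus X_i\otimes\R$ is the element $\sum\lambda_i(p_i)/H_i$ of $\ns(\Qb^\times\otimes\R)$. The height is a norm on this space. We call $\lambda$ a \emph{relation} if its symbol has infinitesimal height.
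\end{definition}

Given varieties $Y_i\ni p_i$, we put $Y=\prod Y_i$. We write $X_i^0$ and $X^0$ for the characters constant on $Y_i$ and on $Y$.

\begin{proposition}\label{large}
Assume that $H_1$ is infinite, and let $Y_i$ be the locus of $p_i$ over $\K_{o(H_i)}$. If a space of relations is full on $Y$, then $Y$ is a point.
\end{proposition}

\begin{proposition}\label{bounded}
Assume that $H_1=1$, and let $Y_i$ be the locus of $p_i$ over $k_0$. If $S$ is a space of relations, then $\ker_YS$ lies in the span of $X_1^0\oplus X_2\oplus\dots\oplus X_s$.
\end{proposition}

Both are proved in Appendix~\ref{app}.

\begin{corollary}\label{indep}
In the setting of Proposition~\ref{large}, let $S$ be a space of real characters. Then $\ker_YS$ lies in the span of $X^0$ in each of the following cases:
\begin{enumerate}
\item[(a)] the relations have codimension at most $1$ in $S$;
\item[(b)] each symbol from $S$ is infinitely close to an element of $\Qb^\times\otimes\R$.
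\end{enumerate}
Moreover,
\begin{enumerate}
\item[(c)] if $Y$ is not a point, the relations have dimension less than $\dim Y$ modulo $X^0$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma~\ref{ax} we may pass to a quotient configuration and assume that $S$ is full. We must show that its dimension $r$ modulo $X^0$ is at most $\dim Y$.

If $S$ consists of relations, then $Y$ is a point and $r=0$. Thus, in any configuration, relations that are independent modulo $X^0$ give independent forms. They are not full unless $Y$ is a point, which proves (c). Case (a) follows from (c).

For (b), the hypotheses form a countable type that is realised with $H_1$ arbitrarily large. By saturation we can therefore juxtapose $j$ copies of the configuration, each with scales infinitely larger than those of the previous one, and each with loci of total dimension at most $\dim Y$. The tuples in $S^j$ with sum $0$ are relations. So $(j-1)r\leq j\dim Y$ by (c). As $j$ is arbitrary, $r\leq\dim Y$.
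\end{proof}

Suppose that each vector $e_j$ of a basis of $X$ has been assigned a level $i(j)$. The \emph{shadow} of an internal real space of characters is the standard part of its image under $\sum c_je_j\mapsto\sum c_jH_{i(j)}e_j$. It is a real space of the same dimension. The shadow of a lattice is that of its span.

\begin{theorem}\label{SP}
Let $z\in G(\K)$ have multiplicatively independent coordinates. Let $\cR\subseteq\ns X$ be the lattice of internal characters that are trivial at $z$. Then $\td(z)\geq\rk\cR$.
\end{theorem}
\begin{proof}
Choose $1=H_1\ll\dots\ll H_s$ so that the lattices $X_i=\{\chi:h(\chi(z))=O(H_i)\}$ exhaust $X$, and so that for $i\geq2$ the members of $X_i\setminus X_{i-1}$ have height $\asymp H_i$. Let $G_i$ be the torus with character lattice $X_i$, and $p_i$ the image of $z$ in it. Take a basis of $X$ adapted to this filtration, and regard each $e_j$ as a character of the first factor $G_{i(j)}$ in which it occurs.

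The shadow $S_0$ of $\cR$ consists of relations. So does the span $S_1$ of the lattices $X_{i-1}$, viewed in the factors $G_i$ for $i\geq2$. Put $S=S_0\oplus S_1$.

Let $Y_i$, $Y_i'$ and, for $i\geq2$, $Y_i''$ be the loci of $p_i$ over $\Qb$, $k_0$ and $\K_{o(H_i)}$. For each $i$, embed in $\C$ a countable field over which $p_i$ and its loci are defined. Make these images algebraically independent of each other and of a field of definition of $S$. Then all three kernels can be computed at the point $p$.

Let $\lambda\in S\otimes\C$ vanish on the tangent space of $Y$ at $p$. It vanishes on that of $Y'$. By Proposition~\ref{bounded}, $\lambda_1$ is in the span of characters whose values at $p_1$ lie in $k_0\cap\K_{O(1)}=\Qb$. So $(\lambda_2,\dots,\lambda_s)$ lies in the complexification of a space satisfying Corollary~\ref{indep}(b). It vanishes on the tangent space of $Y''$, hence lies in $S_1\otimes\C$. Thus $\lambda_1$ is a combination of real relations between multiplicatively independent algebraic numbers, and $\lambda_1=0$.

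We have shown that $\ker_YS$ lies in the span of $S_1$. Therefore
\[
\rk\cR+\sum_{i<s}\dim Y_i=\dim S_0+\rk_YS_1=\rk_YS\leq\sum_{i\leq s}\dim Y_i .
\]
Since $\dim Y_s=\td(z)$, we are done.
\end{proof}

\subsection{Strong subgroups}
A subgroup of $\ns\C^\times$ is \emph{closed} if it contains all roots, of standard order, of its elements. The least one is the group $\mu$ of standard roots of unity. For closed $A$, let $F_A$ be the algebraic closure of $\Q(A)$, and let $A\langle x\rangle$ be the closed group generated by $A$ and $x$.

Fix a subring $R\subseteq\ns\Z$. For closed $B$ of finite rank over $A$, let $\ell(B/A)$ be the dimension of $B$ over $A$ in the vector space $\ns\C^\times\otimes_R\operatorname{Frac}R$, and put
\[\delta(B/A)=\td(F_B/F_A)+\ell(B/A)-\rk(B/A).\]
We call $A$ \emph{strong} if $\delta(B/A)\geq0$ for all such $B$. The function $\delta$ is additive in towers, and $\delta(BA'/A')\leq\delta(B/B\cap A')$. Consequently, if $A$ is strong, any extension that minimises $\delta(\cdot/A)$ among those containing a given finite set is strong.

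\begin{lemma}\label{strong}\mbox{}
\begin{enumerate}
\item Every closed subgroup $A\subseteq\C^\times$ of finite rank is strong. In particular, $\mu$ is strong.
\item If $A$ is small and strong, there is $b$ such that $A\langle b\rangle$ is strong and $\delta(A\langle b\rangle/A)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By transfer $\ell(A/\mu)=\rk(A/\mu)$, so $\delta(A/\mu)=\td F_A$. Let $z$ be a basis over $\mu$ of an extension $B$ of $A$, and let $\cR$ be its lattice of internal relations. The internal derivations of $\ns\C$ have field of constants $\K$, and they have rank at least $\td F_A$ on $z$. Let $\Lambda$ consist of the characters with $\chi(z)\in\K$. Corollary~\ref{axcor} gives
\[\td(z/\K)\geq\rk\cR-\rk\cR_\Lambda+\td F_A.\]
By Theorem~\ref{SP}, the values of $\Lambda$ have transcendence degree at least $\rk\cR_\Lambda$. Hence $\delta(B/\mu)\geq\td(z)-\rk\cR\geq\td F_A$.

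(2) By saturation there is an internal derivation $D\neq0$ that kills $A$. Take $b$ with $Db\neq0$. If $B\supseteq A\langle b\rangle$ and $B_0=B\cap\ker D$, then $\delta(B_0/A)\geq0$, and $\delta(B/B_0)\geq1$ by Corollary~\ref{axcor}. On the other hand, an extension of rank one has $\delta\leq1$.
\end{proof}

\section{Likely intersections}

Let $T\subseteq G$ be an internal subtorus, with annihilator $\cR\subseteq\ns X$ of rank $n$. We call $T$ \emph{free} if $\cR\cap X=0$. For a variety $V\subseteq G$, the pair $(V,T)$ is \emph{rotund} if $\dim V_\Lambda\geq\rk\cR_\Lambda$ for all $\Lambda\subseteq X$. By Lemma~\ref{ax}, this holds exactly when the forms coming from $\cR$ are independent on $V$, that is, when $V\to G/T$ is dominant.

\begin{theorem}\label{EC}
Over $\K$ or $\ns\C$, let $V$ and $T$ be free and let $(V,T)$ be rotund. Then every coset of $T$ meets $V$ in a Zariski dense set.
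\end{theorem}

A variety is free exactly when the forms $dz_j/z_j$ are independent over the constants \cite[Lemma 4]{Ax71}, and this is a first-order condition. So, by saturation, the case of $\K$ gives Theorem~\ref{C} over $\Qb$. The Lefschetz principle gives Theorem~\ref{C} over $\C$, and transfer gives the case of $\ns\C$. It remains to treat $\K$.

\subsection{Reductions}
We argue by lexicographic induction on $(\dim G,n,\dim V)$. The case $n=0$ is trivial. After translating $V$, the coset is $T$ itself. Take $R=\ns\Z$. Among the closed subgroups $B\subseteq\K^\times$ of finite rank that contain the parameters of $V$ and of a given proper closed subset, choose one with $\delta(B/\mu)$ minimal. It suffices to find a point of $V\cap T$ that is generic in $V$ over $F_B$.

We use the minimality of $B$ in the following form. Let $c$ be a point of a torus over $\K$, killed by a lattice $\cR'$ of internal characters, and let $\Lambda_B=\{\chi:\chi(c)\in B\}$. Then
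\begin{equation}\label{key}
\td(c/F_B)\geq\rk\cR'-\rk\cR'_{\Lambda_B}.
\end{equation}

\begin{claim}
We may assume that $\dim V=n$, and that $\dim V_\Lambda>\rk\cR_\Lambda$ whenever $0\neq\Lambda\neq X$.
\end{claim}
\begin{proof}
Suppose that $\dim V>n$. Let $z$ be generic in $V$, let $c$ be a generic tuple over $F_B(z)$, and put $c_0=\sum c_jz_j$. If $z$ is not algebraic over a subfield $E\subseteq F_B(z)$, then $c_0$ is transcendental over $E(c)$. So the locus $V'$ of $z$ over $F_B(c,c_0)^{\mathrm{alg}}$ satisfies $\dim V'_\Lambda=\min(\dim V_\Lambda,\dim V-1)$. It is free and rotund, and the induction applies to it.

Suppose now that $\dim V=n$, and that $\Lambda\neq0$ is maximal among proper sublattices with $\dim V_\Lambda=\rk\cR_\Lambda$. By induction and saturation, $T_\Lambda$ contains a generic point $z_1$ of $V_\Lambda$. Let $V'$ and $gT'$ be components of the fibres of $V$ and $T$ over $z_1$. The pair $(V',T')$ is rotund. If both members are free, the induction applies.

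Otherwise some $\chi\notin\Lambda$ is constant on $V'$ or on $T'$. In either case equality also holds for the saturation of $\Lambda+\Z\chi$, which must therefore be $X$. The ambient fibre is then a copy of $\Gm$, in which one of $V'$ and $gT'$ is a point and the other is everything. So some $c\in V\cap T$ lies over $z_1$. Since $V_\Lambda$ is free, $\Lambda_B\cap\Lambda=0$, and $\Lambda_B$ has rank at most $1$. Since $T$ is free, $\cR_{\Lambda_B}=0$. By \eqref{key}, $c$ is generic.
\end{proof}

\subsection{Degrees on curves}
For $\eta\in\bigwedge^n\ns(X\otimes\R)$, let $\Delta(\eta)$ be the largest absolute value of the determinant that $\eta$ induces on an asymptotic torus of $V$.

\begin{lemma}\label{curve}
Let $\cR'\subseteq\cR$ be saturated of rank $n-1$, and let $\omega$ generate $\bigwedge^{n-1}\cR'$. There is an internal curve $C\subseteq V$, killed by $\cR'$, that contains a generic point of $V$ over $F_B$. There are also an internal Euclidean norm on characters and a number $\Pi>0$ such that:
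\begin{enumerate}
\item $\Delta(\eta)\lesssim\|\eta\|/\Pi$ for all $\eta$;
\item $\Delta(\omega\wedge\psi)\asymp\|\omega\wedge\psi\|/\Pi$ and $\deg_C\psi\asymp\|\omega\wedge\psi\|/\|\omega\|$ for all $\psi\in\ns X$;
\item every basis of $\cR$ has a member $\rho$ with $\|\chi\|\lesssim\|\rho\|$ for all $\chi\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction, $\cR'$ kills a generic point of $V$. It imposes only $n-1$ equations, so $C$ exists. Let $X_0$ consist of the standard characters that are constant on $C$. Choose $H_1\ll\dots\ll H_s$ and $X_0\subsetneq\dots\subsetneq X_s=X$ so that the members of $X_i\setminus X_{i-1}$ have degree $\asymp H_i$ on $C$. Take an adapted basis $(e_j)$.

Heights on a curve are asymptotically proportional to degrees. So there are an infinite $H$ and a point $z\in C(\K)$, generic in $V$ over $F_B$, such that $F_B\subseteq\K_{o(H)}$ and $h(\psi(z))=(\deg_C\psi+o(1))H$. The last equality can be required for any countably many internal characters $\psi$ given in advance.

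The values $e_j(z)$, grouped by level $i\geq1$, form a configuration with scales $HH_i$. Its loci $Y_i$ over $\K_{o(HH_i)}$ are free. With $F_i=F_B(X_i(z))^{\mathrm{alg}}$ we have $d_i:=\dim Y_i\leq\td(F_i/F_{i-1})$. The shadow of the image of $\cR'$ modulo $X_0$ consists of relations. Corollary~\ref{indep}(c) gives
\[n-1-\rk\cR'_{X_0}<\sum d_i\leq n-\dim V_{X_0}.\]
By Claim 1, $X_0=0$ and $\sum d_i=n$. So $Y_i$ is also the locus over $F_{i-1}$.

Make the $e_j$ orthogonal with $\|e_j\|=H_{i(j)}$, and put $\Pi=\prod H_i^{d_i}$. On an asymptotic torus of $V$, the lattice $X_i$ has rank at most $d_1+\dots+d_i$. So any $n$ of the $e_j$ that are independent on it have product of norms at least $\Pi$. This gives (1).

For (2) we may assume that $\psi\notin\cR'$. Let $L$ be the span of $\cR'$ and $\psi$. Its shadow is full on $Y$ by Corollary~\ref{indep}(a), so it maps isomorphically to the characters of a product of asymptotic tori. These tori come from valuations $\nu_i\colon F_i^\times\to\Q^{d_i}$, trivial on $F_{i-1}$ and with residue field $F_{i-1}$. Compose them to a valuation $\nu=(\nu^{(i)})$ of $F_s$, where $\nu^{(i)}$ agrees with $\nu_i$ on $F_i$. If $\lambda\in L$ is a unit vector and $\bar\lambda$ is its shadow, then
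\[H_i\,\nu^{(i)}(\lambda)=\nu_i(\bar\lambda_i)+o(1).\]
Indeed, the lower levels contribute $0$ and the higher levels contribute $o(1)$. So $\nu$ has determinant $\asymp1/\Pi$ on an orthonormal basis of $L$. This proves the first estimate.

The degree is half the $\ell^1$-norm of the divisor. It vanishes on $\cR'$, so the triangle inequality gives $\deg_C\psi\lesssim\|\omega\wedge\psi\|/\|\omega\|$. If the degree were infinitely smaller, the whole shadow of $L$ would consist of relations, contrary to Corollary~\ref{indep}(c).

For (3), an internal character of norm $o(H_s)$ lies in $\ns X_{s-1}$. As $\dim V_{X_{s-1}}<n$, rotundity prevents a basis of $\cR$ from lying there.
\end{proof}

\begin{lemma}\label{goodcurve}
One can choose $\cR'$ so that, if $\cR=\cR'\oplus\ns\Z u$, then $\deg_C\chi\lesssim\deg_Cu$ for all $\chi\in X$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{curve} to any $\cR'$. For the resulting norm, take a reduced basis $\rho_1,\dots,\rho_n$ of $\cR$. Thus $\prod\|\rho_j\|\asymp\|\rho_1\wedge\dots\wedge\rho_n\|$, and $u=\rho_n$ is the longest member. Put $\omega'=\rho_1\wedge\dots\wedge\rho_{n-1}$. By (1), (3) and (2), in that order,
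\[\Delta(\omega'\wedge\chi)\lesssim\|\omega'\|\,\|\chi\|/\Pi\lesssim\|\omega'\wedge u\|/\Pi\asymp\Delta(\omega'\wedge u).\]
The function $\Delta$ does not depend on the curve. Now apply Lemma~\ref{curve} again, to the lattice generated by $\rho_1,\dots,\rho_{n-1}$. On the new curve, (2) gives $\deg\chi/\deg u\asymp\Delta(\omega'\wedge\chi)/\Delta(\omega'\wedge u)$.
\end{proof}

\subsection{Counting the solutions}
Take $C$ and $u$ from Lemma~\ref{goodcurve}. The zeros $P$ of $u-1$ on the smooth projective model of $C$ have orders $e_P$ with sum $\deg u>0$. Let $\Lambda\subseteq X$ satisfy $\cR_\Lambda\neq0$, let $b\colon\Lambda\to B$ be a homomorphism, and let $m\geq1$ be standard. We say that $P$ is \emph{bad of type} $(\Lambda,b,m)$ if $\ord_P(\chi-b(\chi))\geq e_P/m$ for all $\chi$ in a basis of $\Lambda$. The inequality then holds for all $\chi\in\Lambda$.

\begin{claim}
Some zero of $u-1$ is not bad of any type.
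\end{claim}
\begin{proof}
Fix a type and a basis $\chi_1,\dots,\chi_r$ of $\Lambda$. The divisors of $u,\chi_1,\dots,\chi_r$ have norm $O(\deg u)$. Since $\cR_\Lambda\neq0$, they span an internal space of dimension at most $r$. By Dirichlet's box principle, for every standard $\epsilon>0$ there is a nontrivial standard combination $\psi=\chi u^l$, with $\chi\in\Lambda$, such that $\deg\psi\leq\epsilon\deg u$.

As $T$ is free, $\psi\notin\cR'$, so $\psi$ is nonconstant by Lemma~\ref{curve}(2). At a zero of the given type, $\psi-b(\chi)$ vanishes to order at least $e_P/m$. So these zeros have total order at most $m\epsilon\deg u$. Each type therefore accounts for $o(\deg u)$. There are countably many types, and the claim follows by saturation.
\end{proof}

Fix such a zero $P$, and put $e=e_P$. Expand the coordinates $z$ as internal Laurent series in a parameter $\tau$ at $P$. Let $v$ be the order of vanishing, taken modulo the convex subgroup of hyperintegers that are $o(e)$. The graded ring of $v$ is a domain containing $\K$. The derivation $\tau\,d/d\tau$ does not decrease orders, so it acts on this ring and on its fraction field.

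The initial form $\ini\chi(z)$ is a constant exactly when $\ord(\chi(z)-c_\chi)\gtrsim e$ for some $c_\chi\in\K^\times$, and it then equals $c_\chi$. Let $\Lambda$ be the lattice of these characters, and let $c=(c_\chi)$.

For $\rho\in\cR$ we have $\ord(\rho(z)-1)\geq e$. So $\cR_\Lambda$ kills $c$, and the derivation annihilates the forms $d\log\rho$ at $\ini z$. As $P$ is not bad, $\cR_{\Lambda_B}=0$. Hence \eqref{key} gives $\td(c/F_B)\geq\rk\cR_\Lambda$. If $\Lambda\neq X$, Corollary~\ref{axcor} gives $\td(\ini z/\K)\geq n-\rk\cR_\Lambda+1$, and then $\td(\ini z/F_B)>n$. This is impossible, because passing to initial forms preserves algebraic dependence over $F_B$.

So $\Lambda=X$. The point $c=z(P)$ lies in $V\cap T$ and has transcendence degree $n$ over $F_B$. This proves Theorems~\ref{EC} and~\ref{C}.\qed

\section{Types and definable sets of exponents}

For $\bn\in\ns\Z^k$, let $K_\bn$ be $\ns\C$ with the corresponding power maps, and let $M_\bn$ be its multiplicative module. In $K_\bn$ the predimension is taken with $R=\Z[\bn]$.

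We use the Baur--Monk theorem \cite[Chapter 2]{Pre88}. Every module formula is equivalent to a Boolean combination of positive primitive (pp) formulas and sentences. The theory of a module is determined by the indices between its pp subgroups in one variable, all infinite indices being identified.

A consistent pp formula over $A$ defines a coset of an internal algebraic subgroup. Its dimension is computed from ranks of polynomial matrices at $\bn$, so it depends only on the theory of $M_\bn$. Linear elimination shows that $\ell(x/A)$ is the least dimension of such a coset containing $x$. In particular, if $\ell(x/A)$ is the length of $x$, the module type of $x$ over $A$ is determined by the module type of $A$.

\begin{lemma}\label{gcd}
If $\bn$ and $\bn'$ satisfy the same gcd conditions, then $M_\bn\equiv M_{\bn'}$.
\end{lemma}
\begin{proof}
Write a pp formula additively as $\exists y\,(Uy+bx=0)$, where $U$ and $b$ have polynomial entries. Let $r$ be the rank of $U(\bn)$, and let $D_r$ denote the gcd of the minors of size $r$. By the Smith normal form, the formula defines the kernel of the power map with exponent $D_{r+1}(U|b)/D_r(U)$. A product of gcds is a gcd of products. So the statement that two such subgroups are nested with a given finite index is a Boolean combination of gcd conditions.
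\end{proof}

\begin{proposition}\label{bf}
Let $A$ and $A'$ be small strong subgroups of $K_\bn$ and $K_{\bn'}$. Let $f\colon F_A\to F_{A'}$ be a field isomorphism that restricts to a bijection $A\to A'$, elementary for the modules. Then $f|_A$ is elementary.
\end{proposition}
\begin{proof}
We show that these maps form a back-and-forth system. Every nonzero element lies in a strong extension of $A$ of finite rank. So it suffices to extend $f$ to a minimal proper strong extension $B$ of finite rank over $A$.

Let $b\in B\setminus A$. A group that minimises $\delta(\cdot/A)$ between $A\langle b\rangle$ and $B$ is strong, hence equals $B$. It follows that either $B$ has rank one over $A$, or else $\delta(B/A)=0$ and every $b\in B\setminus A$ has $\td(b/F_A)=\ell(b/A)=1$.

Suppose that $B=A\langle b\rangle$, and fix a coherent system of roots of $b$. There are three cases.
\begin{itemize}
\item If $\td(b/F_A)=\ell(b/A)=1$, send $b$ to an element given by Lemma~\ref{strong}(2), with any coherent system of roots.
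\item If $b\in F_A$, keep $f$. Strongness gives $\ell(b/A)=\ell(f(b)/A')=1$, so the module types agree.
\item If $\ell(b/A)=0$, realise the module type of $B$ over $A'$. Strongness makes both $b$ and its image transcendental, so the field types agree.
\end{itemize}
In each case the image of $B$ is strong.

In the remaining case, let $x$ be a basis of $B$ over $A$. We realise over $A'$ both the field type and the module type of a coherent system of roots of $x$. By saturation it suffices to treat one root, which we rename $x$, and one module formula. We may assume that this formula defines $\Gamma\setminus\bigcup_t\Gamma_t$, where the $\Gamma_t\subseteq\Gamma$ are pp cosets over $A$ and $\dim\Gamma=\ell(x/A)$.

Transport these sets by $f$, and choose $g\in\Gamma'\setminus\bigcup\Gamma_t'$. Let $gT$ be the component of $\Gamma'$ through $g$, and let $V$ be the transported locus of $x$ over $F_A$. For every $\Lambda$ we have $\dim T_\Lambda=\ell(\Lambda(x)/A)$ and $\dim V_\Lambda=\td(\Lambda(x)/F_A)$. So $V$ and $T$ are free, and $(V,T)$ is rotund because $A$ is strong.

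By Theorem~\ref{EC}, some $x'\in gT$ is generic in $V$ over $F_{A'}$. It avoids the $\Gamma_t'$ of full dimension, since these miss $gT$. It is multiplicatively independent over $A'$, so strongness of $A'$ gives $\ell(x'/A')\geq\dim T$. Hence it also avoids the $\Gamma_t'$ of smaller dimension. The image $B'$ of $B$ obtained in this way has $\delta(B'/A')=0$, so it is strong.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We saw in the introduction that gcd conditions are defined by sentences. Conversely, by saturation, it suffices to show that $K_\bn$ and $K_{\bn'}$ agree on $\varphi$ whenever $\bn$ and $\bn'$ satisfy the same gcd conditions. Their modules are then elementarily equivalent by Lemma~\ref{gcd}.

Let $A\subseteq\C^\times$ be the closed group generated by the nonzero parameters of $\varphi$. It is strong in both structures by Lemma~\ref{strong}(1). The primitive roots of unity of a given order form a definable set on which the automorphisms of the module act transitively. So the identity of $\mu$ is elementary for the modules. Any basis $a$ of $A$ over $\mu$ has $\ell(a/\mu)$ equal to its length, in both structures. Hence the identity of $A$ is elementary for the modules too, and Proposition~\ref{bf} applies.
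\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Suppose that $a\in K_\bn$ and $a'\in K_{\bn'}$ satisfy the same formulas of the stated shape. We may discard their zero coordinates. Let $A\ni a$ minimise $\delta(\cdot/\mu)$. By saturation, the field type and module type of $A$ over $a$ are realised over $a'$ by a closed group $A'$ with the same predimension. By symmetry $A'$ is a minimiser too, so both groups are strong. By Proposition~\ref{bf}, $a$ and $a'$ have the same type. The first assertion follows by compactness.

Every small infinite set of nonzero elements lies in a strong group $A$ of the same cardinality. By Proposition~\ref{bf}, a type over $A$ is determined by the field type and module type of a countable tuple. Fields that are algebraically closed and modules are stable, so there are at most $|A|^{\aleph_0}$ types over $A$. Thus $K_\bn$ is stable. Every ultraproduct of the standard structures is elementarily equivalent to some $K_\bn$.
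\end{proof}

\begin{corollary}\label{periodic}
For every sentence $\varphi$ with complex parameters, the set of $n\geq1$ such that $(\C,x\mapsto x^n)\models\varphi$ is eventually periodic.
\end{corollary}
\begin{proof}
Consider a gcd condition in one variable. If all the $P_j$ are zero, it is a polynomial equation. Otherwise, let $D$ be their gcd in $\Z[t]$. Then $\gcd_jP_j(n)=|D(n)|\,g(n)$ with $g$ periodic. If $D$ divides $Q$ in $\Q[t]$, the condition is eventually periodic. If it does not, the condition holds only finitely often.
\end{proof}

\begin{remark}
For fixed $s$, the structures $(\overline{\mathbb F}_p,x\mapsto x^s)$ converge to $\C_s$ as $p\to\infty$. So if $s_p$ tends to infinity slowly enough, the ultraproducts of the $(\overline{\mathbb F}_p,x\mapsto x^{s_p})$ considered in \cite{dE22} are stable, and their theory is determined by the limit of $s_p$ in $\widehat\Z$. Some growth restriction is necessary, since $s_p=p$ gives ACFA.
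\end{remark}

\begin{question}
Our proof of Theorem~\ref{A} is not effective. For sentences without parameters, can the gcd conditions be computed from $\varphi$?
\end{question}

\appendix

\section{Proof of Propositions \ref{large} and \ref{bounded}}\label{app}

\subsection{Expansions and the index}
In both propositions $Y_i$ is defined over $\K_{O(H_i)}$. For Proposition~\ref{bounded}, this is because the Galois conjugates of $p_i$ over a field of definition of standard degree are Zariski dense in $Y_i$. In particular $Y_1$ is then defined over $\Qb$.

Put $d_i=\dim Y_i$. We will choose a hyperinteger $w\gg H_s$, and we put $\Omega=\prod(w/H_i)^{d_i}$. An internal set $\cM$ of exponents is \emph{admissible} if $|\lambda_i|=O(w/H_i)$ for its members. The corresponding monomials span a space of dimension $O(\Omega)$ on $Y$.

Choose a tuple $t_i$ of $d_i$ coordinates that are algebraically independent on $Y_i$. Since $p$ is generic, $\tau=t/t(p)-1$ is a system of local parameters at $p$. Let $\partial_\alpha P$ be the coefficient of $\tau^\alpha$ in the expansion of $P|_Y$. The \emph{weight} of $\alpha$ is $\sum|\alpha_i|H_i/w$. The \emph{index} of $P$ is the least weight of an $\alpha$ with $\partial_\alpha P\neq0$.

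\begin{lemma}\label{taylor}
Let $\cM$ be admissible, and let $\alpha$ have weight at most $\sigma$, where $0<\sigma<1/2$ is standard. Then
\[h\big((\partial_\alpha z^\lambda)_{\lambda\in\cM}\big)\leq h\big((p^\lambda)_{\lambda\in\cM}\big)+O(\sigma\log(1/\sigma)\,w),\]
with a constant independent of $\sigma$.
\end{lemma}
\begin{proof}
Write each coordinate of $G_i$ as $z_j=z_j(p)(1+g_j(\tau_i))$. Its separable equation over $t_i$ takes the form $g_j=A_j(\tau_i,g_j)$. Here $A_j$ is a polynomial over $\K_{O(H_i)}$ with no constant term and no term linear in $g_j$ alone.

The method of majorants gives numbers $R_{i,v}\geq1$ with $\sum_v\log R_{i,v}=O(H_i)$ and the following properties. At a finite place, the coefficient of $\tau_i^{\gamma}$ in $g_j$ is at most $R_{i,v}^{|\gamma|}$. At an infinite place, $|g_j|\leq\sigma$ on the polydisc of radius $\sigma/R_{i,v}$.

Hence $|\partial_\alpha z^\lambda|_v\leq|p^\lambda|_v\prod R_{i,v}^{|\alpha_i|}$ at the finite places. At the infinite places, Cauchy's inequality gives the same bound multiplied by $e^{O(\sigma w)}\sigma^{-|\alpha|}$. Sum over the places, using $|\alpha|\leq\sum|\alpha_i|H_i\leq\sigma w$.
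\end{proof}

\begin{fact}[Faltings' product theorem, {\cite[Corollary to Theorems 1 and 2]{Eve95}}]\label{product}
Given $d_1,\dots,d_s$ and $\sigma>0$, there is $c$ with the following property. Let $\Phi\neq0$ be a form on $\prod\mathbb P^{d_i}$ with coefficients in a number field $\kappa$, of multidegree $(\delta_i)$ with $\delta_i\geq c\,\delta_{i+1}$. Suppose that $\Phi$ has index at least $\sigma$ at a point, for the weights $1/\delta_i$. Then, for some $i$, the $i$-th component of the point lies on a variety $Z\subsetneq\mathbb P^{d_i}$ of degree at most $c$, defined over an extension of $\kappa$ of degree at most $c$, with $\delta_ih(Z)\leq c(\delta_1+h(\Phi))$.
\end{fact}

Factors with $d_i=0$ are ignored. The case of a single factor follows by adding a dummy one.

\begin{lemma}\label{index}
Let $P$ have admissible support and be nonzero on $Y$. In the setting of Proposition~\ref{large}, assume that $h(P)=o(w)$. In the setting of Proposition~\ref{bounded}, assume that $P$ has coefficients in $\ns\Z$. Then the index of $P$ is infinitesimal.
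\end{lemma}
\begin{proof}
The coordinates of $G_i$ and their inverses act on the function field of $Y_i$, a finite-dimensional space over $\K(t_i)$, by matrices with a common denominator $a_i(t_i)$. These data can be chosen over $\K_{o(H_i)}$ in the first setting and over $k_0$ in the second.

Multiply $P$ by powers $a_i^{O(w/H_i)}$ so that the product $P'$ acts by a polynomial matrix. Let $\Phi(t)\neq0$ be the determinant of this matrix. It has degree $O(w/H_i)$ in $t_i$. By the Cayley--Hamilton theorem, $\Phi/P'$ is a polynomial in $t$ and $P'$. So the index of $\Phi$ at $t(p)$ is at least that of $P$.

If this index is not infinitesimal, Fact~\ref{product} applies with $\delta_i\asymp w/H_i$, and puts some $t_i(p)$ on a proper subvariety of standard degree. In the second setting this subvariety is defined over $k_0$. In the first setting, $h(\Phi)=o(w)$ and $\delta_1=o(w)$, so it has height $o(H_i)$ and is defined over $\K_{o(H_i)}$. Either way we contradict the definition of $Y_i$.
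\end{proof}

Suppose that a space $S$ of relations maps onto the real characters of a product $T$ of subtori $T_i\subseteq G_i$. Let $\alpha$ be an internal character of $T$ with $|\alpha_i|\leq w/H_i$. Lift $(H_i\alpha_i)_i$ to some $\rho\in\ns S$ of size $O(w)$, and round $\rho_i/H_i$ in the directions of $T_i^\perp$. This gives an exponent $\lambda(\alpha)$ that restricts to $\alpha$, with $\lambda(\alpha)_i=\rho_i/H_i+O(1)$. These exponents form an admissible set, and
\begin{equation}\label{thin}
h\big((p^{\lambda(\alpha)})_\alpha\big)=o(w).
\end{equation}

\subsection{Large scales}
\begin{proof}[Proof of Proposition~\ref{large}]
Choose $w$ infinitely larger than $H_s$ and than the discriminant of an internal number field of definition of $Y$. By Fact~\ref{trop}(2), the construction above applies to an asymptotic torus of $Y$. It gives $\gtrsim\Omega$ monomials, which are linearly independent on $Y$ by Fact~\ref{trop}(3). Let $E$ be their span.

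Suppose that a coordinate $y$ of some $G_i$ is nonconstant on $Y_i$, so that $h(y(p))\asymp H_i$. For standard $J$, put $l=\lfloor w/(JH_i)\rfloor$. The space $\sum_{j<J}y^{jl}E$ has dimension $O(\Omega)$ on $Y$, with a constant independent of $J$. So, for $J$ large, the linear system
\[\sum_{j<J}y^{jl}P_j=0\ \text{ on }Y,\qquad P_j\in E,\]
has at least twice as many unknowns as independent equations.

The points of $Y$ at which $t$ is torsion and the leading coefficients of the equations of the other coordinates do not vanish are internally dense. Their $i$-th components have height $o(H_i)$, uniformly. Evaluating at these points expresses the system by equations of height $o(w)$. Siegel's lemma \cite[Section 2.9]{BG06} gives a nonzero solution $(P_j)$ of height $o(w)$.

Take $\alpha$ of least weight such that some $\partial_\alpha P_j$ is nonzero. Its weight is infinitesimal by Lemma~\ref{index}. By Leibniz's rule, $\sum_jy(p)^{jl}\partial_\alpha P_j=0$. By Lemma~\ref{taylor} and \eqref{thin}, the coefficients $\partial_\alpha P_j$ have height $o(w)$. So $h(y(p)^l)=o(w)$, whereas $h(y(p)^l)\asymp w$.
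\end{proof}

\subsection{A lower bound for Mahler measures}
For a Laurent polynomial $f$ over $\Qb$, let $\hat m(f)$ be the sum of its logarithmic Gauss norms at the finite places and its logarithmic Mahler measures at the infinite places. This quantity is nonnegative, additive, and invariant under torsion translations. It is at most $h(f)$ plus the logarithm of the number of terms. Let $\mu^{\mathrm{ess}}$ denote the essential minimum of the height.

\begin{fact}\label{bogo}\mbox{}
\begin{enumerate}
\item For irreducible $f$, we have $\hat m(f)\geq c\deg(f)\,\mu^{\mathrm{ess}}(\{f=0\})$ \cite{Zha95,DP99}.
\item For a free variety $Z\subsetneq\Gm^r$ and $\eta>0$, we have $\mu^{\mathrm{ess}}(Z)\geq c\,(\deg Z)^{-1/\operatorname{codim}Z-\eta}$ \cite{AD03,Cha89}.
\end{enumerate}
The constants $c>0$ depend only on the ambient dimension and on $\eta$.
\end{fact}

The use of an isogeny in the next proof is familiar from work on Bogomolov properties modulo subgroups; compare \cite{Hab09}.

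\begin{lemma}\label{mahler}
Let $Y\subseteq\Gm^r$ be a free variety over $\Qb$ of dimension $d\geq1$. Let $(I|L)$ be a real matrix with $d+1$ rows, whose row space is full on $Y$. Let $\psi$ be the homomorphism with integer matrix $(NI|L_N)$, where $L_N=NL+O(1)$. Let $h(b)=O(N)$, let $f$ be an irreducible equation of $b\,\psi(Y)$, and let $D$ be the degree of $\psi$ on $Y$. Then $D\hat m(f)/N^d\to\infty$ as $N\to\infty$, uniformly in $b$.
\end{lemma}
\begin{proof}
Some $d$ rows of $\psi$ have determinant $\asymp N^d$ on an asymptotic torus. The degree of a field extension is at least a ramification index, so $D\deg f\gtrsim N^d$. By Fact~\ref{bogo}(1), it suffices to show that the essential minimum of $b\,\psi(Y)$ tends to infinity.

Otherwise, for some infinite $N$, there is an internal, internally dense set of points $z\in Y$ with $h(b\,\psi(z))=O(1)$. By saturation we may assume that all of them are generic over $\Qb$. If one had infinite height $H$, the rows of $(I|L)$ would be relations for the configuration $(H,z)$. They would be full on its locus over $\K_{o(H)}$, contrary to Proposition~\ref{large}. So these points have height $O(1)$.

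Put $r'=r-d-1$. Pull $Y$ back by the isogeny $(v,v')\mapsto(vv'^{-L_N},v'^N)$, which has degree $N^{r'}$. On the preimage, $v$ and $v'$ are monomials in $z$ with bounded rational exponents, so the preimage has degree $O(N^{r'})$. Also $v^N=\psi(z)$. After translation by $(b^{1/N},1)$, one of its components has a dense set of points of height $O(1/N)$. This component is free of codimension $r'+1$, which contradicts Fact~\ref{bogo}(2).
\end{proof}

\subsection{The bounded scale}
\begin{proof}[Proof of Proposition~\ref{bounded}]
By Lemma~\ref{ax} we may assume that $S$ is full. Suppose that the conclusion fails. Then $d:=d_1\geq1$, and some element of $\ker_YS$ is nonzero on a cocharacter $\xi$ of $G_1$ that annihilates $X_1^0$. The hyperplane $S\cap\xi^\perp$ is therefore still full. By Fact~\ref{trop}, it maps onto the real characters of an asymptotic torus $T_1\times T'$, where $T'=\prod_{i\geq2}T_i$.

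It follows that $S$ maps onto the real characters of $T'$. It also follows that $S$ contains $\lambda_0,\dots,\lambda_d$, trivial on $T'$, whose first components are independent modulo $X_1^0$ and full on $Y_1$. Choose coordinates in which $Y_1$ is the product of a free variety and a point. Change the basis $(\lambda_j)$ so that its matrix on the free coordinates is $(I|L)$.

For a large standard $N$, choose characters $\psi_j=N\lambda_j+O(1)$ that are trivial on $T'$ and keep the block $NI$. Take $\beta$ from Fact~\ref{trop}(3), with $h(\beta_i)=O(H_i)$. Put $b=\psi(1,\beta_2^{1/H_2},\dots,\beta_s^{1/H_s})$, so that $h(b)=O(N)$. Let $f(u_0,\dots,u_d)$ be an irreducible equation of $b\,\psi(Y_1)$, and let $D$ be the degree of $\psi$ on $Y_1$. Given any standard $M$, Lemma~\ref{mahler} lets us choose $N$ so that
\[\gamma:=MN^d/(2D)\leq\hat m(f)/2.\]
After renumbering, $u_0$ occurs in $f$ with two different exponents. Choose an internal prime $q\gg H_s$, and put $w=q^2$. In the rest of the proof, the constants in the leading terms do not depend on $M$ or $N$.

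Let $\cM$ be the set of exponents $\lambda(\alpha)+\lambda'(\rho)+\chi$, where:
\begin{itemize}
\item $\alpha$ is a character of $T'$ with $|\alpha_i|\leq w/H_i$;
\item $\rho\in\ns\Z^{d+1}$ satisfies $|\rho|\leq w/N$ and $q\mid\rho_0$;
\item $\lambda'(\rho)$ has the same first component as $\rho\cdot\psi$, and for $i\geq2$ its $i$-th component is trivial on $T_i$ and equals $(\rho\cdot\psi)_i/H_i+O(1)$;
\item $\chi$ is one of $D$ characters of $G_1$ that form a basis of the function field of $Y_1$ over that of $\psi(Y_1)$.
\end{itemize}
These exponents are distinct, and $\cM$ is admissible, with $|\cM|\asymp DN^{-d-1}w\Omega/q$. By \eqref{thin}, and because $\psi_j-N\lambda_j=O(1)$,
\begin{equation}\label{nearthin}
h\big((p^\lambda)_{\lambda\in\cM}\big)=O(w/N).
\end{equation}

\begin{claim}
No nonzero polynomial supported on $\cM$, with integer coefficients of absolute value at most $e^{\gamma q}$, vanishes on $Y$.
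\end{claim}
\begin{proof}
Suppose that one does. By Fact~\ref{trop}(3), its nonzero part for some $\alpha$ vanishes on $Y_1\times\{\beta\}$. Separating the characters $\chi$, we obtain a nonzero polynomial $\Psi=\sum_\rho c_\rho\epsilon_\rho u^\rho$ that vanishes on $b\,\psi(Y_1)$. Here the $c_\rho$ are among the given coefficients. The $\epsilon_\rho$ come from rounding, and are monomials in $\beta$ with bounded rational exponents. So $\hat m(\Psi)\leq\gamma q+o(q)$.

As $q\mid\rho_0$, the polynomial $\Psi$ is divisible by the $q$ pairwise coprime polynomials $f(\zeta u_0,u_1,\dots,u_d)$ with $\zeta^q=1$. So $\hat m(\Psi)\geq q\,\hat m(f)\geq2\gamma q$, a contradiction.
\end{proof}

The polynomials on $\cM$ with integer coefficients in $[0,e^{\gamma q}]$ therefore give at least $\exp(c\,(M/N)\,w\Omega)$ distinct functions on $Y$, for a standard $c>0$.

Let $\kappa$ be a field of definition of $Y$ of standard degree. At each infinite place of $\kappa$, give the span of these functions the quotient of the supremum norm on coefficients. This span has dimension $O(\Omega)$, and our functions have norm $e^{o(w)}$. For standard $\epsilon>0$, they fall into $\exp(O(\epsilon w\Omega))$ classes of diameter at most $e^{-\epsilon w}$ at all infinite places simultaneously. So, for some standard $\epsilon\gtrsim M/N$, two of them lie in the same class.

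Their difference $P$ has integer coefficients and is nonzero on $Y$. At each infinite place it agrees on $Y$ with a polynomial on $\cM$ whose coefficients are at most $e^{-\epsilon w}$. By Lemma~\ref{index}, $\partial_\alpha P\neq0$ for some $\alpha$ of infinitesimal weight. The product formula, Lemma~\ref{taylor} and \eqref{nearthin} give
\[0=\sum_v\log|\partial_\alpha P|_v\leq-\epsilon w+O(w/N)+o(w).\]
This is absurd when $M$ is large.
\end{proof}

\begin{thebibliography}{BKW10}
\bibitem[AD03]{AD03} F. Amoroso and S. David, \emph{Minoration de la hauteur normalis\'ee dans un tore}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[ALS15]{ALS15} F. Amoroso, L. Leroux and M. Sombra, \emph{Overdetermined systems of sparse polynomial equations}, Found. Comput. Math. 15 (2015).
\bibitem[Ax71]{Ax71} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).
\bibitem[Bay09]{Bay09} M. Bays, \emph{Categoricity results for exponential maps of 1-dimensional algebraic groups and Schanuel conjectures for powers and the CIT}, DPhil thesis, Oxford, 2009.
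\bibitem[BDK26]{BDK26} F. Barroero, G. A. Dill and L. K\"uhne, \emph{Intersecting a curve in an abelian variety with multiples of another curve}, arXiv:2610.10212.
\bibitem[BG06]{BG06} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.
\bibitem[BKW10]{BKW10} M. Bays, J. Kirby and A. J. Wilkie, \emph{A Schanuel property for exponentially transcendental powers}, Bull. London Math. Soc. 42 (2010).
\bibitem[Cha89]{Cha89} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).
\bibitem[dE22]{dE22} C. d'Elb\'ee, \emph{Generic multiplicative endomorphism of a field}, arXiv:2212.02115.
\bibitem[DG25]{DG25} G. A. Dill and F. Gallinaro, \emph{Likely intersections in powers of the multiplicative group}, arXiv:2506.07550.
\bibitem[DP99]{DP99} S. David and P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa 28 (1999).
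\bibitem[Eve95]{Eve95} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995).
\bibitem[FGS08]{FGS08} M. Filaseta, A. Granville and A. Schinzel, \emph{Irreducibility and greatest common divisor algorithms for sparse polynomials}, in Number theory and polynomials, Cambridge University Press, 2008.
\bibitem[Hab09]{Hab09} P. Habegger, \emph{A Bogomolov property for curves modulo algebraic subgroups}, Bull. Soc. Math. France 137 (2009).
\bibitem[Hru04]{Hru04} E. Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.
\bibitem[Koi05]{Koi05} P. Koiran, \emph{The limit theory of generic polynomials}, in Logic Colloquium '01, Lect. Notes Log. 20, 2005.
\bibitem[Lau84]{Lau84} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).
\bibitem[MS15]{MS15} D. Maclagan and B. Sturmfels, \emph{Introduction to tropical geometry}, Amer. Math. Soc., 2015.
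\bibitem[OAI26]{OAI26} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026, github.com/openai/math.
\bibitem[Pre88]{Pre88} M. Prest, \emph{Model theory and modules}, Cambridge University Press, 1988.
\bibitem[Zha95]{Zha95} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).
\bibitem[Zil02]{Zil02} B. Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. 65 (2002).
\bibitem[Zil03]{Zil03} B. Zilber, \emph{Raising to powers in algebraically closed fields}, J. Math. Log. 3 (2003).
\bibitem[Zil15]{Zil15} B. Zilber, \emph{The theory of exponential sums}, arXiv:1501.03297.
\end{thebibliography}

\end{document}
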